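\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumitem,a4wide}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Proj}{Proj}
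\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\let\ges\geqslant
\let\les\leqslant

\begin{document}

\title[Moving multiples of curves]{Curves of negative canonical degree\\ have moving multiples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a smooth projective variety of dimension at least three in characteristic zero, every curve of negative canonical degree has a multiple which moves. This was known in positive characteristic, by Mori's Frobenius argument, and for threefolds, by work of Koll\'ar. For these curves it answers the question, going back to Hartshorne, whether a curve with ample normal bundle has a moving multiple; the ampleness turns out to be unnecessary.

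We deduce the result from a statement about fibrations over curves: a section whose normal bundle has positive degree has a moving multiple. The proof uses jets of large order, and does not involve reduction modulo a prime.
\end{abstract}

\maketitle

\section*{Introduction}

Let $C$ be an irreducible curve on a smooth projective variety $X$ of dimension $n$, such that $K_X\cdot C<0$. In positive characteristic, Mori \cite{mori} observed that the normalization of $C$ acquires deformations after being composed with a high power of the Frobenius morphism. Thus, if $C$ is not rational, the cycle $p^eC$ moves. By bending and breaking, one obtains rational curves of bounded degree, whose existence can be transferred to characteristic zero (cf. \cite{mori,mm}). The deformations of $p^eC$ cannot be transferred in this way, because their degree grows with $p$. One is left with the following problem.

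\begin{question*}
Suppose that the characteristic is zero, $n\ges3$, and $K_X\cdot C<0$. Does some multiple of $C$ move in $X$?
\end{question*}

Let $g$ be the geometric genus of $C$. If the source is allowed to vary, the deformations of the normalization morphism depend on at least
\[
-K_X\cdot C-(n-3)(g-1)
\]
parameters. Hence the answer is positive for $g\les1$, and also for $n=3$; Koll\'ar used the latter fact in his study of extremal rays on threefolds (cf. \cite{kol-rays}, \cite[\S II.1]{kol-book}). For $n\ges4$ and $g\ges2$, the estimate gives nothing when $-K_X\cdot C\les(n-3)(g-1)$. By Hurwitz's formula, passing to a covering of the curve does not help. To our knowledge, the question has remained open in this range.

A related problem comes from Hartshorne's conjecture that a multiple of a smooth subvariety with ample normal bundle moves in a large family (cf. \cite[Ch.~III, \S4]{hart}). Fulton-Lazarsfeld \cite{fl} gave a counterexample, in which the subvariety is a surface. For curves, the existence of a moving multiple is an open question, known when $n=2$ or $g\les1$ (cf. \cite[\S1.1]{ottem}). Campana-Flenner \cite{cf} treated the zero section of an ample vector bundle. The positivity of the numerical class of the curve is studied by Ottem \cite{ottem} and Lau \cite{lau}; see also \cite{wu}.

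Our main results are the following. The precise meaning of `moving' is given in \ref{def:move}: the multiple is a member of a pencil of effective cycles which sweeps out a surface.

\begin{theorem*}
Over an algebraically closed field of characteristic zero, the following statements hold:
\begin{enumerate}[leftmargin=5ex]
\item[\rm(i)] {\rm(cf.~\ref{thm:K})}
Let $X$ be a smooth projective variety of dimension at least three. Every irreducible curve $C\subset X$ with $K_X\cdot C<0$ has a moving multiple.
\item[\rm(ii)] {\rm(cf.~\ref{thm:section})}
Let $\cX\to B$ be a morphism from a projective variety to a smooth curve, which is smooth along a section. If the normal bundle of the section has positive degree, then the section has a moving multiple.
\end{enumerate}
\end{theorem*}

Only a degree is assumed to be positive: the normal bundle may have quotients of arbitrarily negative degree. In particular, every curve on a Fano manifold of dimension at least three has a moving multiple, and so does every smooth curve with ample normal bundle on a manifold with big anticanonical class (cf.~\ref{cor:hart}). We do not settle Hartshorne's question for arbitrary curves with $K_X\cdot C\ges0$, and we do not claim that the deformations cover $X$.

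The proof of (ii) compares two rates of decay, and the article is divided accordingly. In the first part, we construct surface germs of order $k$ along a covering of the section. Their self-intersection, divided by the degree of the covering, is at least a constant times $(\log k)/k$. The logarithm comes from the slope of the jet bundles of Green-Griffiths \cite{gg}. It is the factor used by them and by Demailly \cite{dem}, with the opposite sign, to produce jet differentials on varieties of general type.

In the second part, we truncate such a germ and solve one algebraic equation. This produces an algebraic surface, and the normalized self-intersection drops by at most a constant times $1/k$. For large $k$ it remains positive. The last section contains applications and examples.

\section{Preliminary notions}

\begin{notation}
The ground field $\kk$ is algebraically closed, of characteristic zero. Varieties are reduced and irreducible. The letters $B,B'$ stand for smooth, connected, projective curves, and $g(B)$ for the genus. Pull-backs of line bundles are often denoted by the same letter. We let
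\[
H_k:=1+\frac12+\dots+\frac1k .
\]
For a line bundle $L$ on $B'$, we denote by $\Tot(L)=\Spec\big(\bigoplus_{j\ges0}L^{-j}\big)$ its total space. The tautological section $t\in H^0(\Tot(L),L)$ vanishes along the zero section, which we identify with $B'$. Let $\Tot_k(L)$ be the subscheme defined by $t^{k+1}=0$. For a line bundle $A$ on $B'$, one has
\begin{equation}\label{eq:trunc}
H^0(\Tot_k(L),A)=\bigoplus_{j=0}^kH^0(B',A\otimes L^{-j})\,t^j\;\subset\;H^0(\Tot(L),A).
\end{equation}
\end{notation}

\subsection{Moving multiples}

\begin{definition}\label{def:move}
Let $C$ be an irreducible curve on a projective variety $X$. We consider morphisms $\varphi:S\to X$, where $S$ is a smooth projective surface and $\dim\varphi(S)=2$.
\begin{enumerate}[leftmargin=5ex]
\item[(i)]
We say that $C$ \emph{has a moving multiple} if, for some $\varphi$, there are linearly equivalent, non-zero, effective divisors $M,M'$ on $S$, without common components, such that $\varphi(\Supp M)\subset C$.
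\item[(ii)]
A \emph{positive surface along $C$} is a triple $(S,\varphi,Z)$, where $Z$ is a nef and effective $\mathbb Q$-divisor on $S$ with connected support, such that $Z^2>0$ and $\varphi(\Supp Z)\subset C$.
\end{enumerate}
\end{definition}

In the situation (i) we have $M^2=M\cdot M'\ges0$. The Hodge index theorem implies that $M$ is not contracted by $\varphi$, so $\varphi_*M=mC$ with $m\ges1$. Hence the push-forward of the pencil spanned by $M$ and $M'$ is a family of effective cycles, parametrized by $\PP^1$, which contains $mC$ and sweeps out $\varphi(S)$. For $\kk=\mathbb C$, it follows that every analytic neighbourhood of $C$ contains infinitely many compact curves.

\begin{lemma}\label{lm:pos-move}
If there is a positive surface along $C$, then $C$ has a moving multiple.
\end{lemma}

\begin{proof}
The divisor $Z$ is nef and big, so there is $a\ges1$ such that $aZ$ is integral and $h^0(S,aZ)\ges2$. Let $M$ be the difference between $aZ$ and the fixed part of $|aZ|$, and let $M'$ be a general member of $|M|$.
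\end{proof}

\subsection{Mumford's pull-back}

We use the intersection theory of \cite{mum} in the following form.

\begin{lemma}\label{lm:mum}
Let $\Sigma,E_1,\dots,E_l$ be distinct irreducible curves on a smooth projective surface, such that the matrix $(E_i\cdot E_j)$ is negative definite. Let $Z=\Sigma+\sum a_iE_i$ be the unique $\mathbb Q$-divisor of this form with $Z\cdot E_i=0$ for all $i$. Then $Z$ is effective, its support is connected, $Z\cdot\Sigma=Z^2$, and $Z\cdot\Gamma\ges0$ for every irreducible curve $\Gamma\neq\Sigma$.
\end{lemma}

\begin{proof}
Write $\sum a_iE_i=E^+-E^-$, with $E^\pm$ effective and without common components. Then $0=Z\cdot E^-\ges-(E^-)^2$, so $E^-=0$. A connected component $E$ of $Z$ which does not contain $\Sigma$ would satisfy $E^2=Z\cdot E=0$, which is impossible. The remaining statements follow from the definition and the effectivity of $Z$.
\end{proof}

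\section*{\textbf{Part~I:\hspace{2ex}Jets along a section}}

In this part, $\cC\to B$ is a morphism of varieties and $\tau:B\to\cC$ is a section, along which the morphism is smooth of relative dimension $\rho\ges1$. We denote by $\cI$ the ideal of $\tau(B)$ and by $\cE:=(\cI/\cI^2)^\vee$ its normal bundle. We fix an integer $k\ges1$.

\section{The slope of the jet bundles}

Let $\cJ$ be the $\cO_B$-algebra of functions on the space of relative $k$-jets centred on the section. That is, for an $\cO_B$-algebra $R$, the homomorphisms $\cJ\to R$ correspond to the homomorphisms of $\cO_B$-algebras
\[
\cO_\cC/\cI^{k+1}\to R[t]/(t^{k+1})
\]
which send $\cI$ into $(t)$. Over a small open subset $U\subset B$ we have $\cO_\cC/\cI^{k+1}\cong\cO_U[u_1,\dots,u_\rho]/(u_1,\dots,u_\rho)^{k+1}$. A jet is given by $u_i\mapsto\sum_{j=1}^ku_{ij}t^j$, so
\begin{equation}\label{eq:local}
\cJ|_U=\cO_U[\,u_{ij}\mid 1\les i\les\rho,\;1\les j\les k\,].
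\end{equation}
The rescaling of $t$ determines a grading $\cJ=\bigoplus_{m\ges0}\cJ_m$, for which $u_{ij}$ has weight $j$. Each $\cJ_m$ is a vector bundle on $B$. The computation below is the one of Green-Griffiths, over a one-dimensional base.

\begin{lemma}[cf. \cite{gg,dem}]\label{lm:slope}
Let $D:=\rho k$. For $m\to\infty$, one has
\[
\rk\cJ_m\sim\frac{m^{D-1}}{(D-1)!\,(k!)^\rho},
\qquad
\frac{\deg\cJ_m}{m\cdot\rk\cJ_m}\longrightarrow-\frac{H_k}{k}\cdot\frac{\deg\cE}{\rho}.
\]
\end{lemma}

\begin{proof}
Let $\cJ_+$ be the ideal of elements of positive weight. Modulo $\cJ_+^2$, a change of the coordinates $u_i$ acts on $(u_{1j},\dots,u_{\rho j})$ through its linear part. Thus $\cJ_+/\cJ_+^2$ is the direct sum of $k$ copies of $\cE^\vee$, of weights $1,\dots,k$. The powers of $\cJ_+$ induce a filtration of $\cJ_m$, whose graded bundle is
\[
\bigoplus_{a_1+2a_2+\dots+ka_k=m}\Sym^{a_1}(\cE^\vee)\otimes\dots\otimes\Sym^{a_k}(\cE^\vee).
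\]
The slope of a summand is $-(a_1+\dots+a_k)\deg\cE/\rho$. Therefore $\deg\cJ_m=-\ell_m\deg\cE/\rho$, where $\ell_m$ is the sum of the ordinary degrees of the monomials of weight $m$ in the $u_{ij}$. The generating functions are:
\[
\sum_m(\rk\cJ_m)z^m=G(z):=\prod_{j=1}^k(1-z^j)^{-\rho},
\qquad
\sum_m\ell_mz^m=\rho\,G(z)\sum_{j=1}^k\frac{z^j}{1-z^j}.
\]
Their leading terms at $z=1$ are $(k!)^{-\rho}(1-z)^{-D}$ and $\rho H_k(k!)^{-\rho}(1-z)^{-D-1}$, respectively. The other poles are roots of unity. They have strictly smaller order, because the factor $j=1$ does not contribute to them. This gives the first estimate, and also
\[
\ell_m\sim\frac{\rho H_k\,m^D}{D!\,(k!)^\rho}\sim\frac{H_k}{k}\cdot m\cdot\rk\cJ_m,
\]
which implies the second one.
\end{proof}

\section{Germs of large slope}

\begin{definition}\label{def:germ}
A \emph{$k$-germ along $\tau$} consists of a finite morphism $\nu:B'\to B$, a line bundle $L$ on $B'$, and a $B$-morphism $\gamma:\Tot_k(L)\to\cC$ whose restriction to $B'$ is $\tau\circ\nu$. It is \emph{constant} if $\gamma$ factors through $\tau(B)$. Its \emph{slope} is $\deg L/\deg\nu$.
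\end{definition}

In the coordinates \eqref{eq:local}, $\gamma$ is given by a section of $L^{-j}$ for each $u_{ij}$. Hence, for fixed $\nu$ and $L$, the $k$-germs correspond to the homomorphisms of graded $\cO_{B'}$-algebras
\begin{equation}\label{eq:graded}
\nu^*\cJ\to\bigoplus_{m\ges0}L^{-m}.
\end{equation}
The constant germ corresponds to the homomorphism which vanishes on $\cJ_+$.

For $k=1$, the next statement is the familiar relation between curves on a projective bundle and line sub-bundles over finite coverings (compare \cite{cf}).

\begin{proposition}\label{prop:germ}
For any rational number $s<\dfrac{H_k}{k}\cdot\dfrac{\deg\cE}{\rho}$, there is a non-constant $k$-germ along $\tau$ of slope greater than $s$.
\end{proposition}

\begin{proof}
Choose $w\ges1$ such that the algebra $\bigoplus_m\cJ_{wm}$ is generated by $\cJ_w$. Then $W:=\Proj\cJ$ is a projective variety of dimension $D=\rho k$, with a projection $q:W\to B$, and $\Lambda:=\cO_W(w)$ is a relatively very ample line bundle. Let $F$ be the class of a fibre of $q$.

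\smallskip
\noindent\textit{Claim 1.}\quad There is an irreducible curve $\Gamma\subset W$, dominating $B$, with $(\Lambda+swF)\cdot\Gamma<0$.

For $m\gg0$, we have $q_*\Lambda^m=\cJ_{wm}$ and the higher direct images vanish. Suppose moreover that $swm$ is an integer. The Riemann-Roch theorem on $B$ and Lemma~\ref{lm:slope} yield:
\begin{align*}
\chi\big(W,m(\Lambda+swF)\big)
&=\deg\cJ_{wm}+\big(swm+1-g(B)\big)\rk\cJ_{wm}\\
&=wm\cdot\rk\cJ_{wm}\cdot\Big(s-\frac{H_k}{k}\cdot\frac{\deg\cE}{\rho}+o(1)\Big).
\end{align*}
This is asymptotic to a negative multiple of $m^D$, so $(\Lambda+swF)^D<0$. By Kleiman's theorem, the top self-intersection of a nef divisor is non-negative (cf. \cite[Theorem 1.4.9]{laz}). Thus $\Lambda+swF$ has negative degree on some irreducible curve $\Gamma$. It is not contained in a fibre, since $\Lambda$ is relatively ample.

\smallskip
\noindent\textit{Claim 2.}\quad There are a finite morphism $B'\to\Gamma$ and a non-constant $k$-germ $(\nu,L,\gamma)$, where $\nu$ is the composition $B'\to\Gamma\to B$, such that the pull-back of $\Lambda$ to $B'$ is $L^{-w}$.

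The generic point of $\Gamma$ lifts to $\Spec\cJ\setminus V(\cJ_+)$, over a finite extension $\kk(B')$ of $\kk(\Gamma)$. We obtain a homomorphism of $\cO_B$-algebras $\theta:\cJ\to\kk(B')$, which is non-zero on $\cJ_+$. For a closed point $b\in B'$, let
\[
n_b:=\min\Big\{\frac{\ord_b\theta(f)}{m}\;\Big|\;m\ges1,\;f\in(\cJ_m)_{\nu(b)}\Big\}
=\min_{i,j}\frac{\ord_b\theta(u_{ij})}{j}.
\]
The second expression shows that $k!\,n_b$ is an integer, and that $n_b=0$ for all but finitely many $b$. We adjoin to $\kk(B')$ the $k!$-th root of a function which has simple zeros at these finitely many points. Afterwards, all the $n_b$ are integers.

Let $L:=\cO_{B'}(\sum_bn_b\,b)$. By construction, $\theta$ sends $\nu^*\cJ_m$ into $L^{-m}\subset\kk(B')$. Hence it defines a homomorphism \eqref{eq:graded}, and the corresponding germ is non-constant.

If $f\in\cJ_m$ achieves the minimum at $b$, then $\theta(f^w)$ generates $L^{-wm}$ there. But $f^w$ is a homogeneous polynomial of degree $m$ in elements of $\cJ_w$, so $\nu^*\cJ_w\to L^{-w}$ is surjective. Therefore the homomorphism defines a morphism $B'\to W$ which pulls back $\Lambda$ to $L^{-w}$. It agrees with $B'\to\Gamma$ at the generic point, thus everywhere.

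\smallskip
The two claims give $-w\deg L+sw\deg\nu<0$, as desired.
\end{proof}

\section*{\textbf{Part~II:\hspace{2ex}From germs to algebraic surfaces}}

In this part, $\cX$ is a projective variety, $\pi:\cX\to B$ is a morphism, and $\sigma:B\to\cX$ is a section, along which $\pi$ is smooth of relative dimension $r\ges1$. We denote by $\cN$ the normal bundle of $\sigma(B)$.

\section{An algebraization criterion}

\subsection{A hypersurface model}\label{ssct:model}

We fix an embedding $\cX\subset\PP^N$ and let $A:=\sigma^*\cO_\cX(1)$.

\begin{lemma}\label{lm:model}
General linear forms $x_0,\dots,x_r,y$ on $\PP^N$ define a finite morphism
\[
h=\big(\pi,[x_0:\dots:x_r:y]\big):\cX\to B\times\PP^{r+1}.
\]
Its image $\cY$ is defined by a form $P(x,y)$, of some degree $e$, whose coefficients are sections of a line bundle $A_0$ on $B$. Moreover, the following properties are satisfied:
\begin{enumerate}[leftmargin=5ex]
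\item[\rm(i)] $h:\cX\to\cY$ is an isomorphism over a neighbourhood of the generic point of $h(\sigma(B))$;
\item[\rm(ii)] the section $\sigma^*(\partial P/\partial y)\in H^0(B,A_0\otimes A^{e-1})$ is non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\dim\cX=r+1$, the $r+2$ forms have no common zero on $\cX$. Thus $h$ is finite and $\cY$ is a prime divisor in $B\times\PP^{r+1}$.

Let $X_0\subset\PP^N$ be the geometric generic fibre of $\pi$, and $o\in X_0$ the smooth point given by $\sigma$. The union $J$ of the embedded tangent space at $o$ and of the lines joining $o$ to the other points of $X_0$ has dimension at most $r+1$. The linear forms with coefficients in $\kk$ are Zariski dense among those with coefficients in $\overline{\kk(B)}$. So we may assume that $x_0,\dots,x_r,y$ have no common zero on $J$, and that $x_0,\dots,x_r$ have no common zero on the tangent space.

The first condition says that the fibre of $h$ through $o$ is the reduced point $o$. As $h$ is finite, this implies (i). The second one says that the tangent hyperplane to $h(X_0)$ at $h(o)$ does not contain $[0:\dots:0:1]$, which is (ii).
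\end{proof}

We fix such a model and define
\begin{equation}\label{eq:delta}
\delta:=\deg(A_0\otimes A^{e-1})\ges0.
\end{equation}
Let $\cC\to\cX$ be the $\mathbb G_m$-torsor of isomorphisms $\cO_\cX(1)\to\pi^*A$. On $\cC$, the forms $x_0,\dots,x_r,y$ become sections of $A$, which satisfy $P(x,y)=0$. By the definition of $A$, the section $\sigma$ lifts to a section $\tau:B\to\cC$. Its normal bundle $\cE$ is an extension of $\cN$ by $\cO_B$, so
\begin{equation}\label{eq:E}
\rk\cE=r+1,\qquad\deg\cE=\deg\cN.
\end{equation}

\subsection{Truncation of a germ}

The essential point in the next statement is that $\delta$ depends neither on $k$ nor on the covering $\nu$.

\begin{proposition}\label{prop:alg}
Suppose that, for some $k\ges1$, there is a non-constant $k$-germ along $\tau$ of slope greater than $\delta/(k+1)$. Then there is a positive surface along $\sigma(B)\subset\cX$.
\end{proposition}

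\begin{proof}
Let $(\nu,L,\gamma)$ be the germ; note that $\deg L>0$. By \eqref{eq:trunc}, the sections $\gamma^*x_i$ and $\gamma^*y$ of $A$ extend to sections $\xi_i$ and $\eta$ on the whole $\Tot(L)$. We write $\xi=(\xi_0,\dots,\xi_r)$. Since $P(\xi,\eta)$ vanishes on $\Tot_k(L)$, we have
\[
P(\xi,\eta)=t^{k+1}c,\qquad c\in H^0\big(\Tot(L),A_0\otimes A^e\otimes L^{-k-1}\big).
\]
Let $V$ be the total space of $L\oplus A$ over $B'$, with tautological sections $t$ and $v$. We identify $B'$ with the zero section $\{t=v=0\}$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
P(\xi,\eta+v)=t^{k+1}c+vQ,\qquad Q\in H^0(V,A_0\otimes A^{e-1}).
\end{equation}
The restriction of $Q$ to $B'$ is $\nu^*\sigma^*(\partial P/\partial y)$, which is non-zero. Hence the zero scheme of \eqref{eq:taylor} contains $B'$ and is smooth at its generic point, where $t$ is a local equation of $B'$. Let $S_1\subset V$ be its unique irreducible component containing $B'$.

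Let $S$ be a resolution of a projective compactification of $S_1$, and $S^\circ\subset S$ the pre-image of $S_1$. We call a curve in $S^\circ$ \emph{exceptional} if it is contracted by the proper, birational morphism $S^\circ\to S_1$. Let $\Sigma$ be the strict transform of $B'$, and $E_1,\dots,E_l$ the exceptional curves lying over points of $B'$. Their intersection matrix is negative definite (cf. \cite{mum}), so Lemma~\ref{lm:mum} yields a divisor $Z=\Sigma+\sum a_iE_i$. Its support is contained in $S^\circ$. Thus $Z$ can be intersected with divisors on $S^\circ$, and it is orthogonal to all the exceptional curves. The projection formula gives
\begin{equation}\label{eq:degrees}
Z\cdot\dv(t)=\deg L,\qquad Z\cdot\dv(Q)=\delta\deg\nu.
\end{equation}

\smallskip
\noindent\textit{Claim 1.}\quad $Z^2\ges\deg L-\dfrac{\delta\deg\nu}{k+1}>0$. In particular, $Z$ is nef.

On $S^\circ$, we write
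\[
\dv(t)=\Sigma+R+(\text{exceptional curves}),
\]
where the components of $R$ are non-exceptional and distinct from $\Sigma$. Let $\Gamma$ be one of them. The section $v$ does not vanish identically on $\Gamma$, because $\Sigma$ is the only non-exceptional curve on which both $t$ and $v$ vanish. The relation $vQ=-t^{k+1}c$ holds on $S^\circ$, so
\[
\ord_\Gamma Q\ges(k+1)\ord_\Gamma t.
\]
It follows that $\dv(Q)-(k+1)R$ is effective. It does not contain $\Sigma$, so its intersection with $Z$ is non-negative. By \eqref{eq:degrees}, we obtain $(k+1)\,Z\cdot R\les\delta\deg\nu$, and
\[
Z^2=Z\cdot\Sigma=\deg L-Z\cdot R\ges\deg L-\frac{\delta\deg\nu}{k+1}.
\]

\smallskip
\noindent\textit{Claim 2.}\quad The sections $\xi_0,\dots,\xi_r,\eta+v$ determine a rational $B$-map $\varphi:S\dashrightarrow\cX$. It is regular near $\Supp Z$, and $\varphi(\Supp Z)=\sigma(B)$.

Along $B'$, these sections are the coordinates of $h\circ\sigma\circ\nu$, so they have no common zero there. Since \eqref{eq:taylor} vanishes on $S^\circ$, they define a $B$-morphism from a neighbourhood of $\Supp Z$ to $\cY$. It maps $\Sigma$ onto $h(\sigma(B))$, hence it lifts to a rational map $\varphi$ to $\cX$, by \ref{lm:model}(i). The lift is regular on the same neighbourhood, because $h$ is finite and $S$ is normal. We have $\varphi(\Sigma)=\sigma(B)$. The other components of $Z$ are contracted in $\cY$, thus in $\cX$. Their images belong to $\sigma(B)$, because $\Supp Z$ is connected.

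\smallskip
\noindent\textit{Claim 3.}\quad The image of $\varphi$ is two-dimensional.

Otherwise, the image is $\sigma(B)$. At the generic point of $\Sigma$, the section $Q$ is invertible, so $v\equiv0\bmod t^{k+1}$. At that point, the subscheme $\{t^{k+1}=0\}$ of $S$ is therefore identified with $\Tot_k(L)$, and the restriction of $\varphi$ is identified with the composition
\[
\bar\gamma:\Tot_k(L)\xrightarrow{\;\gamma\;}\cC\to\cX.
\]
Thus $\bar\gamma$ factors through $\sigma(B)$ generically. The same holds everywhere, since $\Tot_k(L)$ has no embedded points. Then $\gamma$ takes values in $\sigma^*\cC=B\times\mathbb G_m$, so it is given by a function on $\Tot_k(L)$ equal to $1$ on $B'$. But $H^0(B',L^{-j})=0$ for $j\ges1$. Hence this function is $1$ and the germ is constant, a contradiction.

\smallskip
Finally, we eliminate the indeterminacy of $\varphi$ by blowing up points outside $\Supp Z$. Then $(S,\varphi,Z)$ is a positive surface along $\sigma(B)$.
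\end{proof}

\section{Existence of moving multiples}

\subsection{Sections of positive normal degree}

\begin{theorem}\label{thm:section}
Let $\pi:\cX\to B$ be a morphism from a projective variety to a smooth projective curve, which is smooth along a section $\sigma$. Suppose that the normal bundle $\cN$ of $\sigma(B)$ has positive degree. Then there is a positive surface along $\sigma(B)$. In particular, $\sigma(B)$ has a moving multiple.
\end{theorem}

\begin{proof}
We use the notation of \S\ref{ssct:model}. The harmonic series diverges, so there is $k$ such that $H_k\deg\cN>(r+1)\delta$. By \eqref{eq:E}, we have
\[
\frac{\delta}{k+1}\les\frac{\delta}{k}<\frac{H_k}{k}\cdot\frac{\deg\cE}{\rk\cE}.
\]
Proposition~\ref{prop:germ} yields a non-constant $k$-germ along $\tau$ of slope greater than $\delta/(k+1)$. We conclude by Proposition~\ref{prop:alg} and Lemma~\ref{lm:pos-move}.
\end{proof}

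\subsection{Curves of negative canonical degree}

\begin{theorem}\label{thm:K}
Let $X$ be a smooth projective variety of dimension $n$, and $C\subset X$ an irreducible curve with $K_X\cdot C<0$. Then the following statements hold:
\begin{enumerate}[leftmargin=5ex]
\item[\rm(i)] If $C$ is not rational, there is a positive surface along $C$.
\item[\rm(ii)] If $n\ges3$, then $C$ has a moving multiple.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f:B\to C\subset X$ be the normalization.

\smallskip
\noindent(i) The graph of $f$ is a section of $B\times X\to B$. Its normal bundle is $f^*T_X$, of degree $-K_X\cdot C>0$. By Theorem~\ref{thm:section}, there is a positive surface $(S,\varphi,Z)$ along the graph. It is enough to show that the composition $S\to B\times X\to X$ has two-dimensional image.

If this is not the case, its image is $C$. Since $S$ is normal, $\varphi$ lifts to a surjective morphism $\psi:S\to B\times B$. The pre-image in $B\times B$ of the graph of $f$ consists of the diagonal $\Delta$ and of finitely many points. The support of $Z$ is connected, and it is not contracted by $\psi$, because $Z^2>0$. Hence $\psi(\Supp Z)=\Delta$, so there are $a,b>0$ such that $Z\les a\,\psi^*\Delta$ and $\psi_*Z=b\Delta$. As $Z$ is nef, we deduce
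\[
0<Z^2\les a\,Z\cdot\psi^*\Delta=ab\,\Delta^2=ab\,\big(2-2g(B)\big)\les0,
\]
a contradiction.

\smallskip
\noindent(ii) By (i) and Lemma~\ref{lm:pos-move}, it remains to consider the case $B=\PP^1$, which is classical. The scheme $\operatorname{Hom}(\PP^1,X)$ has dimension at least $-K_X\cdot C+n\ges4$ at $f$ (cf. \cite[Theorem II.1.2]{kol-book}). The morphisms of the same degree as $f$, with image $C$, form a $3$-dimensional orbit of $\operatorname{Aut}(\PP^1)$. Therefore there are a smooth projective curve $T$, a point $o\in T$, and a rational map $T\times\PP^1\dashrightarrow X$ with two-dimensional image, which is regular along $\{o\}\times\PP^1$ and equals $f$ there. We eliminate its indeterminacy and take for $M$ a large multiple of the fibre over $o$.
\end{proof}

\begin{remark}
(i) It is enough to assume that $X$ is smooth along $C$: one resolves the singularities away from $C$.

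\noindent(ii) The assumption $n\ges3$ is needed in \ref{thm:K}(ii), because of the $(-1)$-curves on surfaces.
\end{remark}

\section{Applications and examples}

\subsection{Hartshorne's question}

\begin{corollary}\label{cor:hart}
Let $X$ be a smooth projective variety of dimension at least three.
\begin{enumerate}[leftmargin=5ex]
\item[\rm(i)] If $X$ is Fano, then every irreducible curve on $X$ has a moving multiple.
\item[\rm(ii)] Suppose that $-K_X$ is pseudo-effective, of positive numerical dimension (e.g. it is big). Then every smooth curve on $X$ with ample normal bundle has a moving multiple.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement is a special case of \ref{thm:K}. For the second one, we use two properties of a smooth curve $C$ with ample normal bundle. It has non-negative intersection with every effective divisor, thus with every pseudo-effective one (cf. \cite{fl}, \cite[Corollary 8.4.3]{laz}). Moreover, a pseudo-effective divisor of degree zero on $C$ has numerical dimension zero (cf. \cite[Theorem 1]{ottem}). Hence $K_X\cdot C<0$.
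\end{proof}

There is also a relative version, in which the sign of $K_X\cdot C$ is arbitrary.

\begin{corollary}\label{cor:rel}
Let $p:X\to Y$ be a morphism of smooth projective varieties, which is smooth along an irreducible curve $C$ and does not contract it. If $(K_X-p^*K_Y)\cdot C<0$, then a multiple of $C$ moves inside $p^{-1}(p(C))$.
\end{corollary}

\begin{proof}
Let $f:B\to X$ be the normalization of $C$. It defines a section of $B\times_YX\to B$, with normal bundle $f^*T_{X/Y}$. We apply Theorem~\ref{thm:section} to the irreducible component $\cX$ which contains this section. The projection $\cX\to X$ is finite, so the resulting surface is a positive surface along $C$.
\end{proof}

\subsection{Curves with multiple points}

\begin{example}
Let $C\subset\PP^n$, $n\ges3$, be a smooth curve of degree $d$ and genus $g$. We choose arbitrarily $l$ distinct points on it, and denote by $X$ their blow-up. The strict transform of $C$ has anticanonical degree $(n+1)d-(n-1)l$. Suppose that
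\[
(n-1)\,l<(n+1)\,d.
\]
By Theorem~\ref{thm:K}, for some $m\ges1$, the cycle $mC$ is a limit of effective cycles of degree $md$ which do not contain $C$ and have multiplicity $m$ at each of the $l$ points. The dimension estimate recalled in the introduction applies only if $(n-1)l<(n+1)d-(n-3)(g-1)$.
\end{example}

\subsection{Optimality}

Let $L$ be a line bundle on a curve $B$ of genus $g$. We denote by $X$ the projective completion of the total space of $L^{\oplus r}$, and by $C$ the zero section. Then $K_X\cdot C=2g-2-r\deg L$.

Consider an irreducible complete curve in the total space, of degree $m$ over $B$. Each of its $r$ coordinates has a characteristic polynomial, whose coefficients belong to $H^0(B,L^j)$, for $1\les j\les m$. If these groups vanish, the curve is $C$. The cycles close to $mC$ avoid the divisor at infinity, so in this case $mC$ does not move.

\begin{example}
(i) Let $g=1$ and let $L$ be non-torsion, of degree zero. The canonical and the normal degree of $C$ are both zero, and no multiple of $C$ moves. Thus the strict inequalities in Theorems~\ref{thm:section} and~\ref{thm:K} are necessary, in every dimension.

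\smallskip
\noindent(ii) Let $g\ges2$, $r=2g-1$, and let $L$ be general of degree one. Then $K_X\cdot C=-1$ and the normal bundle of $C$ is ample. For $1\les j\les g-1$, the line bundle $L^j$ is general of degree $j$, so it has no sections. Hence $mC$ does not move for $m\les g-1$. In contrast to the case of threefolds, one must pass to a multiple, and it can be arbitrarily large.
\end{example}

\end{document}
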